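\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\oP}{\overline{P}}

\begin{document}
\title{Batchelor's law and homogeneity at infinity for scalars advected by random flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a forced passive scalar on the torus $\T^d$, advected by a smooth
incompressible flow which is statistically homogeneous and is renewed independently at
integer times. We compare its mean power spectrum with the potential of a linear random
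walk on $\R^d$, and we deduce Batchelor's law with its exact constant. For analytic flows
satisfying an accessibility condition, the law $|k|^{-d}$ holds for each individual
Fourier mode $k$, uniformly in the diffusivity. The limit is expressed through a Lyapunov
exponent and the stationary law of a companion affine recursion, which gives the cutoff at
the diffusive scale. The results apply to the Pierrehumbert flow with any amplitude.
\end{abstract}

\section{Introduction and main results}

Let $d\geq2$ and let $\T^d=(\R/2\pi\Z)^d$ carry its normalized Lebesgue measure. We write
$e_k(x)=e^{ik\cdot x}$, $\widehat g(k)=\langle g,e_k\rangle$, $\Z^d_*=\Z^d\setminus\{0\}$,
$V_*=\R^d\setminus\{0\}$, and $\bar\xi=\xi/|\xi|$ for $\xi\in V_*$. Let $U(t,x)$,
$0\leq t<1$, be a random divergence free vector field on $\T^d$. We take independent
copies $U_n$ of $U$ and we set $u(t,x)=U_n(t-n+1,x)$ for $n-1\leq t<n$. For
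$\kappa\in[0,1]$ we consider the equation
\begin{equation}\label{eq:spde}
 dg+(u\cdot\nabla g-\kappa\Delta g)\,dt=b\,dW_t,\qquad g(0)=0 .
\end{equation}
Here $b\neq0$ is a smooth real function of mean zero, and $W$ is a real Brownian motion
independent of $u$. The forcing injects variance at the rate $\chi=\|b\|_{L^2}^2$.
At integer times, \eqref{eq:spde} is an affine recursion in $L^2(\T^d)$,
\begin{equation}\label{eq:aff}
 g_n=S_ng_{n-1}+\beta_n\qquad(n\geq1),
\end{equation}
where $S_n$ is the solution operator of the unforced equation on $[n-1,n]$ and the pairs
$(S_n,\beta_n)$ are i.i.d. We study the stationary power spectrum
\[
 m_\kappa(k)=\lim_{n\to\infty}\E|\widehat{g_n}(k)|^2,\qquad k\in\Z^d_* .
\]
The limit is increasing, and we will see that it is finite even for $\kappa=0$.

Batchelor \cite{Bat} predicted in 1959 that a scalar advected by a smooth chaotic flow
satisfies $m_\kappa(k)\approx|k|^{-d}$ for $1\ll|k|\ll\kappa^{-1/2}$, with a constant
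given by $\chi$ divided by a rate of strain. Kraichnan \cite{Kra} derived this law for
isotropic flows which are white in time. For flows with a positive correlation time there
is a heuristic derivation based on wave packets (see \cite{AFOG,FGV}).

The rigorous results concern sums over many modes. Bedrossian, Blumenthal and
Punshon-Smith \cite{BBP} proved, for velocity fields which include solutions of the
stochastic Navier--Stokes equations, that $\sum_{|k|\leq N}m_\kappa(k)$ lies between two
constant multiples of $\log N$ in Batchelor's range. Their argument uses exponential
mixing, uniformly in $\kappa$. For the random shear flow of Pierrehumbert \cite{Pie},
exponential mixing is proved in \cite{BCG} and its uniformity in $\kappa$ in \cite{CIS}.
Cooperman and Rowan \cite{CR} obtained lower bounds for sums over annuli of constant
width. On the other hand, Blumenthal and Huynh \cite{BH} showed that the law for
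individual modes can fail while the cumulative law holds. We know of no earlier proof of
the law for individual modes, or of the value of the constant, for a smooth flow on the
torus with positive correlation time. We prove both here, for a large class of flows of
the above form.

The limits are expressed in terms of a finite dimensional companion of \eqref{eq:aff}.
Let $\varphi_t$ be the flow of $U$. We define a random matrix and a random quadratic form by
\[
 A=D\varphi_1(0)^{-T}\in SL(d,\R),\qquad Q(\xi)=\int_0^1|D\varphi_t(0)^{-T}\xi|^2\,dt .
\]
Let $(A_n,Q_n)$ be independent copies of $(A,Q)$, let $\Pi_n=A_n\cdots A_1$, and let
$\Gamma$ be the closed semigroup generated by the support of the law of $A$. Our standing
hypotheses are the following.
\begin{itemize}
\item[$C_1$] The law of $U$ is invariant under the translations of $\T^d$. For each $j$,
$\sup_t\|U(t,\cdot)\|_{C^j}$ is bounded by a deterministic constant.
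\item[$C_2$] $\Gamma$ satisfies condition \emph{i-p}: it preserves no finite union of
proper non zero subspaces, and it contains a matrix with a simple dominant eigenvalue.
\end{itemize}
Under these conditions the exponent $\lambda=\lim n^{-1}\E\log|\Pi_n|$ is positive, and
there is a unique symmetric probability $\nu$ on $\Sp$ which is stationary for
$\theta\mapsto A\theta/|A\theta|$ (see Section 2). Consider the recursion
\begin{equation}\label{eq:comp}
 \Theta_n=\frac{A_n\Theta_{n-1}}{|A_n\Theta_{n-1}|},\qquad
 Z_n=\frac{Z_{n-1}+Q_n(\Theta_{n-1})}{|A_n\Theta_{n-1}|^2}.
\end{equation}
If $(\Theta_n)_{n\in\Z}$ is the stationary chain with marginal $\nu$, the stationary
solution of \eqref{eq:comp} at time $0$ is
\begin{equation}\label{eq:Z}
 \Theta=\Theta_0,\qquad
 Z=\sum_{j\leq0}\frac{Q_j(\Theta_{j-1})}{|A_0\cdots A_j\Theta_{j-1}|^2}.
\end{equation}
For $a\geq0$ we define a Radon measure $\Lambda_a$ on $V_*$ by
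\[
 \Lambda_a(\psi)=\frac1\lambda\int_0^\infty
 \E\big[e^{-2ar^2Z}\psi(r\Theta)\big]\frac{dr}r .
\]
In particular $\Lambda_0=\lambda^{-1}\nu\otimes dr/r$ is invariant under dilations. Our
first result is the homogeneity at infinity of the spectrum. It needs no density
assumption.

\begin{theorem}\label{th:weak}
Assume $C_1$ and $C_2$.

1) For every $\gamma>0$, the sums $\sum_k|k|^{-\gamma}m_\kappa(k)$ and
$\sum_{N\leq|k|\leq2N}m_\kappa(k)$ are bounded uniformly in $\kappa\in[0,1]$ and $N\geq1$.

2) If $N\to\infty$ and $\kappa N^2\to a\in[0,\infty)$, then for every $\psi\in C_c(V_*)$,
\[
 \sum_k\psi(k/N)\,m_\kappa(k)\longrightarrow\chi\,\Lambda_a(\psi).
\]
\end{theorem}

\begin{cor}\label{cor:shell}
Assume $C_1$ and $C_2$.

1) If $t>1$, $N\to\infty$ and $\kappa N^2\to0$, then
$\sum_{N\leq|k|<tN}m_\kappa(k)\to(\chi/\lambda)\log t$.

2) As $N\to\infty$, $\sum_{|k|\leq N}m_\kappa(k)\sim(\chi/\lambda)\log N$, uniformly in
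$\kappa\leq N^{-2}$.

3) As $\kappa\to0$, $\sum_km_\kappa(k)\sim(\chi/2\lambda)\log(1/\kappa)$.
\end{cor}

For individual modes we need one more condition. We call \emph{admissible map} the time
$n$ map of the flow of $u$, for any $n\geq1$ and any values of the parameters introduced
below.
\begin{itemize}
\item[$C_3$] We have $U(t,x)=U^{\omega'}(t,x+\sigma)$, where $(\omega',\sigma)$ is uniform
on $\Omega=\T^p\times\T^d$, $p\geq0$. The field $U^{\omega'}(t,x)$ extends holomorphically
in $(\omega',x)$ to a fixed complex neighbourhood of $\Omega$, with a bound independent
of $t$. For every $y\in\T^d\setminus\{0\}$ and every $e\in V_*$, each of the sets
\[
 \{\varphi(y)-\varphi(0):\varphi\text{ admissible}\},\qquad
 \{D\varphi(0)e:\varphi\text{ admissible}\}
\]
has positive Lebesgue measure.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{th:main}
Assume $C_1$, $C_2$ and $C_3$.

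1) There is $C$ such that $m_\kappa(k)\leq C|k|^{-d}$ for all $k\in\Z^d_*$ and
$\kappa\in[0,1]$.

2) There is a continuous function $\rho$ on $\Sp\times[0,\infty)$ such that
$\E[e^{-2aZ};\Theta\in d\theta]=\rho(\theta,a)\,d\theta$, where $d\theta$ is the surface
measure, and
\[
 \lim_{|k|\to\infty}\ \sup_{0\leq\kappa\leq1}
 \Big|\,|k|^dm_\kappa(k)-\frac\chi\lambda\,\rho(\bar k,\kappa|k|^2)\Big|=0 .
\]

3) If $\Gamma=SL(d,\R)$, then $\rho$ is everywhere positive.
\end{theorem}

The basic example is the following. Fix $\alpha>0$, read indices modulo $d$, and let
$\sigma$ be uniform on $\T^d$. For $t\in[\frac{i-1}d,\frac id)$, let $U(t,x)$ be the shear
whose only non zero component is the $i$-th one, equal to
$d\alpha\sin(x_{i+1}+\sigma_{i+1})$. We call this the cyclic shear flow. For $d=2$ it is
the Pierrehumbert flow.

\begin{cor}\label{cor:pie}
For every $d\geq2$ and $\alpha>0$, the cyclic shear flow satisfies $C_1$, $C_2$, $C_3$ and
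$\Gamma=SL(d,\R)$. Hence, as $|k|\to\infty$ and $\kappa|k|^2\to0$,
\[
 m_\kappa(k)\sim\frac\chi\lambda\,\rho(\bar k,0)\,|k|^{-d},
\]
where $\rho(\cdot,0)$ is the positive continuous density of $\nu$. Moreover there are
$c,C,K>0$ such that $c|k|^{-d}\leq m_\kappa(k)\leq C|k|^{-d}$ whenever
$K\leq|k|\leq\kappa^{-1/2}$.
\end{cor}

The plan of the proof comes from the work of Gao, Guivarc'h and Le Page \cite{GGL} on
stable laws for affine recursions in $\R^d$. There the Fourier transform intertwines the
recursion with a companion recursion driven by the transposed matrices. The asymptotics
are then read from homogeneity at infinity, which rests on contraction in H\"older spaces
and on a renewal theorem \cite{Kes,GL}. For the infinite dimensional recursion
\eqref{eq:aff}, the Fourier transform produces a Markov chain on $\Z^d_*$, whose potential
is $m_\kappa$. The intertwining with the walk $\Pi_n\xi$ is now only approximate. However,
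on H\"older functions its error is a negative power of $|k|$, and such an error is
summable against $m_\kappa$. This gives Theorem \ref{th:weak}. For Theorem \ref{th:main}
we show that, up to an arbitrarily small part, an iterate of the chain satisfies a local
limit theorem. This expresses the value at one mode as an average to which Theorem
\ref{th:weak} applies.

Some other ingredients have been used before. The closed equation for the spectrum of a
homogeneous model goes back to \cite{Kra}; see \cite{LTZ} for transport noise on the
torus. Negative powers of the frequency serve as Lyapunov functions in \cite{CDG,DD}.
Submersion properties of the two point motion are used in \cite{BCG}.

\begin{remark}~\\
a) The number $-\lambda$ is the smallest Lyapunov exponent of the flow. If $d=2$, then
$\lambda$ is also the largest one.\\
b) Since $Z$ is bounded below by a positive constant, we have
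$\rho(\theta,a)\leq e^{-ca}\rho(\theta,0)$. This is the cutoff at the scale
$|k|\approx\kappa^{-1/2}$.\\
c) Condition $C_3$ cannot simply be omitted. If $U$ is the cyclic shear flow, the field
$\frac12U(t,2x)$ gives the same law for $(A,Q)$. But it conserves $k$ modulo $2$, so for
$b=\cos x_1$ the spectrum vanishes on all classes but one.\\
d) Independence in time and homogeneity in space are both used. The Navier--Stokes
velocity fields of \cite{BBP} are not covered, and we give no rate of convergence.
\end{remark}

Throughout, $C$ and $c$ are positive constants which do not depend on $\kappa$, $a$, $k$
or $N$.

\section{Homogeneity at infinity for the companion recursion}

By $C_1$, the matrices $A^{\pm1}$ are bounded and $c|\xi|^2\leq Q(\xi)\leq C|\xi|^2$. For
$a\geq0$ we define
\[
 \oP_aF(\xi)=\E\big[e^{-2aQ(\xi)}F(A\xi)\big],\qquad G_a=\sum_{n\geq0}\oP_a^{\,n}.
\]
Let $\delta(\xi,\xi')$ be the sine of the angle between the lines $\R\xi$ and $\R\xi'$.
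We use the following known results.

\begin{pro}\label{pro:known}
Let $A$ be a bounded random element of $SL(d,\R)$, $d\geq2$, such that $\Gamma$ satisfies
condition i-p.

1) There is a unique stationary probability on the projective space. We have $\lambda>0$,
and $n^{-1}\E\log|\Pi_n\theta|\to\lambda$ uniformly in $\theta\in\Sp$.

2) For $\gamma>0$ small enough,
$\E\,\delta(\Pi_n\xi,\Pi_n\xi')^\gamma\leq Ce^{-cn}\delta(\xi,\xi')^\gamma$.

3) If $\psi\in C_c(V_*)$ is even and $\xi\in V_*$, then $G_0\psi(t\xi)\to\Lambda_0(\psi)$
as $t\to0_+$.
\end{pro}

Part 1 is due to Furstenberg and to Guivarc'h and Raugi, and part 2 to Le Page; see
\cite[Part A, Chapters III and V]{BL}. Part 3 is the renewal theorem of
\cite[Theorem B]{GL}, which is based on \cite{Kes}.

By part 1 there is $n$ with $\inf_\theta\E\log|\Pi_n\theta|>0$. Since $\Pi_n^{\pm1}$ is
bounded, $\sup_\theta\E|\Pi_n\theta|^{-\gamma}<1$ for all small $\gamma>0$. By
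submultiplicativity, for such $\gamma$,
\begin{equation}\label{eq:neg}
 \E|\Pi_n\xi|^{-\gamma}\leq Ce^{-cn}|\xi|^{-\gamma}\qquad(n\geq0).
\end{equation}
In particular the series \eqref{eq:Z} converges almost surely. In the rest of this section
we fix $\gamma\in(0,1)$ for which \eqref{eq:neg} and part 2 hold.

Let $K_j=\{2^j\leq|\xi|\leq2^{j+1}\}$. By \eqref{eq:neg},
$G_0\mathbf 1_{K_j}(\xi)\leq C(2^j/|\xi|)^\gamma$. Stopping the walk at its first visit to
$K_j$, we also get $G_0\mathbf 1_{K_j}\leq C$. Hence, for $\psi\geq0$ bounded with compact
support in $V_*$,
\begin{equation}\label{eq:pot}
 \oP_0^{\,M}G_0\psi(\xi)\leq C\min(1,e^{-cM}|\xi|^{-\gamma})\qquad(M\geq0).
\end{equation}
Summing over the annuli $K_j$, we also obtain, for $s,t>0$,
\begin{equation}\label{eq:cross}
 G_0\big[\min(s|\cdot|^2,t|\cdot|^{-\gamma})\big]
 \leq C\sum_{j\in\Z}\min(s4^j,t2^{-\gamma j})
 \leq Cs^{\frac\gamma{2+\gamma}}t^{\frac2{2+\gamma}}.
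\end{equation}
We write $D(\xi,\xi')=|\log(|\xi|/|\xi'|)|+\delta(\xi,\xi')$. This quantity is invariant
under dilations.

\begin{pro}\label{pro:pot}
Let $\psi\in C^1_c(V_*)$ be even and non negative, and let $\Phi_a=G_a\psi$.

1) $0\leq\Phi_a(\xi)\leq C\min(1,|\xi|^{-\gamma})$ and $\Phi_a-\oP_a\Phi_a=\psi$.

2) $|\Phi_a(\xi)-\Phi_a(\xi')|\leq C\,D(\xi,\xi')^{\gamma/2}$.

3) For $\xi\in V_*$, $\Phi_{a'}(t\xi)\to\Lambda_a(\psi)$ as $t\to0_+$ and $a'\to a$.

Moreover $\Lambda_a\oP_a=\Lambda_a$.
\end{pro}

\begin{proof}
Part 1 follows from \eqref{eq:pot}. For part 2, put $\xi_n=\Pi_n\xi$ and
$w_n=\exp(-2a\sum_{j\leq n}Q_j(\xi_{j-1}))$, and define $\xi'_n,w'_n$ in the same way from
$\xi'$. Then $\Phi_a(\xi)=\E\sum_nw_n\psi(\xi_n)$. Let
\[
 X=D(\xi,\xi')+\sum_{n\geq0}\delta(\xi_n,\xi'_n).
\]
By Proposition \ref{pro:known}, $\E X^\gamma\leq CD(\xi,\xi')^\gamma$. The functions
$\log|A\theta|$ and $\log Q(\theta)$ are Lipschitz on the projective space, with a
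deterministic constant. Hence, for all $n$,
\[
 D(\xi_n,\xi'_n)\leq CX,\qquad
 \big|\log Q_{n+1}(\xi_n)-\log Q_{n+1}(\xi'_n)\big|\leq CX .
\]
Since $s\mapsto\exp(-e^s)$ is Lipschitz on $\R$, this gives $|w_n-w'_n|\leq C\min(X,1)$,
with $C$ independent of $a$. Let $\mathcal N$ and $\mathcal N'$ be the numbers of visits of
the two paths to the support of $\psi$. We obtain
\[
 |\Phi_a(\xi)-\Phi_a(\xi')|\leq C\,\E\big[\min(X,1)(\mathcal N+\mathcal N')\big].
\]
By the Markov property, $\E\mathcal N^2\leq2(\sup_\xi\E\mathcal N)^2\leq C$. Since
$\min(X,1)^2\leq X^\gamma$, part 2 follows from the Cauchy--Schwarz inequality.

For part 3, let $0\leq a_1\leq a_2$ and $0\leq F\leq\oP_0^{\,M}\psi$. We have
\[
 0\leq G_{a_1}F-G_{a_2}F=G_{a_1}(\oP_{a_1}-\oP_{a_2})G_{a_2}F
 \leq G_0\big[\min(1,C(a_2-a_1)|\cdot|^2)\,\oP_0^{\,M+1}G_0\psi\big].
\]
So \eqref{eq:pot} and \eqref{eq:cross} give
\begin{equation}\label{eq:res}
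 \sup|G_{a_1}F-G_{a_2}F|\leq C(a_2-a_1)^{\frac\gamma{2+\gamma}}e^{-cM}.
\end{equation}
The case $M=0$ shows that it is enough to treat $a'=a$. The function
$\psi_M=\oP_a^{\,M}\psi$ is even and belongs to $C_c(V_*)$. Near the origin we have
$\Phi_a=G_a\psi_M$. By \eqref{eq:res} with $a_1=0$ and $a_2=a$, and by the renewal theorem,
\[
 \limsup_{t\to0_+}|\Phi_a(t\xi)-\Lambda_0(\psi_M)|\leq Ca^{\frac\gamma{2+\gamma}}e^{-cM}.
\]
Now run \eqref{eq:comp} from $Z_0=0$, with $\Theta_0$ of law $\nu$. The change of variable
$r=s|\Pi_M\Theta_0|$ in the integral against $ds/s$ gives
\[
 \Lambda_0(\psi_M)=\frac1\lambda\int_0^\infty
 \E\big[e^{-2ar^2Z_M}\psi(r\Theta_M)\big]\frac{dr}r .
\]
The pair $(\Theta_M,Z_M)$ has the law of $(\Theta,Z)$ with the series \eqref{eq:Z}
restricted to $j>-M$. Hence $\Lambda_0(\psi_M)\to\Lambda_a(\psi)$, which proves part 3.
The same computation shows that $\Lambda_0\oP_a^{\,M}\to\Lambda_a$ vaguely. As $\oP_a$
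preserves $C_c(V_*)$, we get $\Lambda_a\oP_a=\Lambda_a$.
\end{proof}

\section{The Fourier operators and the intertwining relation}

We will use the following standard consequence of the energy estimates and of duality.
On a bounded time interval, the solution operators of the unforced equation are bounded on
each Sobolev space $H^s$, $s\in\R$, uniformly in $\kappa\in[0,1]$. They preserve the mean
and they are contractions of $L^2$. For $k,l\in\Z^d_*$ we define
\[
 p_\kappa(k,l)=\E|\langle S_1e_k,e_l\rangle|^2,\qquad
 f_\kappa(k)=\E|\widehat{\beta_1}(k)|^2 .
\]
We write $P_\kappa F(k)=\sum_lp_\kappa(k,l)F(l)$, and we let $P_\kappa$ act on measures
from the right. The kernel $p_0$ is Markov. For $\kappa>0$ the row sums of $p_\kappa$ are
less than $1$, and we regard it as a Markov kernel with killing.

By Duhamel's formula, the operators $S_1$ for the diffusivities $\kappa$ and $\kappa'$
differ by at most $C|\kappa-\kappa'|$, as maps from $H^2$ to $L^2$. So
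$\kappa\mapsto p_\kappa(k,\cdot)$ is continuous in $\ell^1$. By It\^o's isometry,
$f_\kappa(k)\leq C_j|k|^{-j}$ for all $j$, and $\sum_kf_\kappa(k)\to\chi$ as $\kappa\to0$.

\begin{lemma}\label{lem:diag}
For $g\in L^2$ of mean zero,
\[
 \E|\langle S_n\cdots S_1g,e_l\rangle|^2=\sum_k|\widehat g(k)|^2p^n_\kappa(k,l).
\]
The spectrum $m^{(n)}_\kappa(k)=\E|\widehat{g_n}(k)|^2$ is equal to
$\sum_{j<n}f_\kappa P^j_\kappa$. Hence $m_\kappa=\sum_{j\geq0}f_\kappa P_\kappa^j$.
\end{lemma}

\begin{proof}
By $C_1$, conjugation by the translation by $y$ does not change the law of $S_1$. Hence
\[
 \E|\langle S_1g,e_l\rangle|^2
 =\E\Big|\sum_k\widehat g(k)e^{ik\cdot y}\langle S_1e_k,e_l\rangle\Big|^2 .
\]
Integration over $y$ gives the case $n=1$, and independence gives the general case. Given
$u$ and $g_{n-1}$, the variable $\beta_n$ is centered. So
$m_\kappa^{(n)}=m_\kappa^{(n-1)}P_\kappa+f_\kappa$.
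\end{proof}

The next lemma is a deterministic WKB approximation, which is uniform in $\kappa$. Let $w$
be a divergence free field on $[0,T]\times\T^d$ with bounded space derivatives of all
orders. Let $\phi_t$ be its flow and let $S$ be the solution operator on $[0,T]$ of
$\partial_tg+w\cdot\nabla g=\kappa\Delta g$. For $k\in\Z^d_*$ we put
\[
 \Psi_t=k\cdot\phi_t^{-1},\qquad
 h_t(\phi_t(x))=\exp\Big(-\kappa\int_0^t|D\phi_s(x)^{-T}k|^2ds\Big),\qquad
 v=h_Te^{i\Psi_T}.
\]
We choose $R$ such that $2|k|/R\leq|\nabla\Psi_t|\leq R|k|/2$, and we write
$\mathcal A=\{R^{-1}\leq|\xi|\leq R\}$.

\begin{lemma}\label{lem:wkb}
For $s\geq0$ and $j\geq0$ we have $\|h_T\|_{C^j}\leq Ce^{-c\kappa|k|^2}$ and
\begin{gather*}
 |\widehat v(l)|\leq C(|k|+|l|)^{-j}\quad\text{if }l/|k|\notin\mathcal A,\\
 \|v\|_{H^{-s}}\leq Ce^{-c\kappa|k|^2}|k|^{-s},\qquad
 \|Se_k-v\|_{H^{-s}}\leq C|k|^{-s-1}.
\end{gather*}
The constants depend only on $s$, $j$, $T$ and the bounds on $w$.
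\end{lemma}

\begin{proof}
We have $h_t=e^{-\kappa q_t}$ with $q_t\geq ct|k|^2$ and $\|q_t\|_{C^j}\leq Ct|k|^2$. Hence
$\|h_t\|_{C^j}\leq Ce^{-c\kappa t|k|^2}$.

If $l/|k|\notin\mathcal A$, then $|\nabla\Psi_t-l|\geq c(|k|+|l|)$, while the higher
derivatives of $\Psi_t$ are $O(|k|)$. For a smooth function $r$, integration by parts
therefore bounds the $l$-th Fourier coefficient of $re^{i\Psi_t}$ by
$C\|r\|_{C^j}(|k|+|l|)^{-j}$. Using Parseval's identity for the other modes, we get, for
$j$ large enough,
\begin{equation}\label{eq:osc}
 \|re^{i\Psi_t}\|_{H^{-s}}\leq C|k|^{-s}\|r\|_{C^j}.
\end{equation}
This proves the two bounds on $v$.

The phase $\Psi_t$ is transported by $w$, and
$(\partial_t+w\cdot\nabla)h=-\kappa|\nabla\Psi|^2h$. Thus
\[
 (\partial_t+w\cdot\nabla-\kappa\Delta)(he^{i\Psi})=re^{i\Psi},\qquad
 r=-\kappa(\Delta h+2i\nabla\Psi\cdot\nabla h+ih\Delta\Psi).
\]
We have $\|r_t\|_{C^j}\leq C\kappa|k|e^{-c\kappa t|k|^2}$, and the integral of this bound
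over $[0,T]$ is at most $C/|k|$. The last estimate follows from \eqref{eq:osc} and
Duhamel's formula.
\end{proof}

We can now compare $P_\kappa$ with $\oP_\kappa$. Let $R$ and $\mathcal A$ correspond to
$w=U$ and $T=1$, and let $\mathcal A'=\{(2R)^{-1}\leq|\xi|\leq2R\}$.

\begin{pro}\label{pro:inter}
Let $\varepsilon\in(0,1)$. For every function $F$ on $V_*$, every $k\in\Z^d_*$ and every
$\kappa\in[0,1]$,
\[
 |P_\kappa F(k)-\oP_\kappa F(k)|\leq
 C|k|^{-\frac\varepsilon{d+4}}\,\|F(|k|\,\cdot)\|_{C^\varepsilon(\mathcal A')}
 +C|k|^{-1}\sup_{\Z^d_*}|F| .
\]
\end{pro}

\begin{proof}
Consider the measures
\[
 \pi=\sum_lp_\kappa(k,l)\delta_{l/|k|},\qquad
 \bar\pi=\E\big[e^{-2\kappa Q(k)}\delta_{A\bar k}\big].
\]
By Lemma \ref{lem:wkb} with $s=0$, $\pi$ differs from
$\E\sum_l|\widehat v(l)|^2\delta_{l/|k|}$ by at most $C/|k|$ in total variation. For
$z\in\R^d$, Taylor's formula gives
\begin{align*}
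 \sum_l|\widehat v(l)|^2e^{il\cdot z/|k|}&=\int v(x+z/|k|)\,\overline{v(x)}\,dx\\
 &=\int h_1(x)^2e^{i\nabla\Psi_1(x)\cdot z/|k|}dx+O\Big(\frac{1+|z|^2}{|k|}\Big).
\end{align*}
We substitute $x=\varphi_1(x')$ and take expectations. By homogeneity, the last integral
becomes the Fourier transform of $\bar\pi$. So the Fourier transforms of $\pi$ and
$\bar\pi$ differ by at most $C(1+|z|^2)/|k|$. Consequently the total masses differ by at
most $C/|k|$, and
\begin{equation}\label{eq:smooth}
 |\pi(H)-\bar\pi(H)|\leq C\|H\|_{C^{d+3}}/|k|
\end{equation}
for $H$ supported in a fixed ball.

Let $\eta$ be a smooth function with values in $[0,1]$, equal to $1$ on $\mathcal A$ and
supported in the interior of $\mathcal A'$. As $\bar\pi$ is carried by $\mathcal A$, we get
$\pi(1-\eta)\leq C/|k|$. This accounts for the second term of the statement. Finally we
mollify $H=\eta F(|k|\,\cdot)$ at the scale $r=|k|^{-1/(d+4)}$. By \eqref{eq:smooth},
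\[
 |\pi(H)-\bar\pi(H)|\leq C\|H\|_{C^\varepsilon}\big(r^\varepsilon+r^{-d-3}/|k|\big),
\]
which is bounded by the first term.
\end{proof}

\begin{pro}\label{pro:green}
For every $\gamma>0$, the sum $\sum_{n\geq0}\sum_lp_\kappa^n(k,l)|l|^{-\gamma}$ is bounded
uniformly in $k\in\Z^d_*$ and $\kappa\in[0,1]$.
\end{pro}

\begin{proof}
We may suppose that $\gamma<1$ and that \eqref{eq:neg} holds. Choose $n_1$ with
$\E|\Pi_{n_1}\xi|^{-\gamma}\leq\frac12|\xi|^{-\gamma}$ for all $\xi$, and set
$L(\xi)=\sum_{j<n_1}\E|\Pi_j\xi|^{-\gamma}$. This function is smooth, positive and
homogeneous of degree $-\gamma$. It satisfies
$\oP_\kappa L\leq\oP_0L\leq L-\frac12|\cdot|^{-\gamma}$. By Proposition \ref{pro:inter}
there is a finite ball $B_0\subset\Z^d_*$, independent of $\kappa$, such that
\begin{equation}\label{eq:drift}
 L-P_\kappa L\geq\tfrac14|\cdot|^{-\gamma}\quad\text{outside }B_0 .
\end{equation}
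So the chain started at $k$ visits $B_0$ with probability at most $L(k)/\min_{B_0}L$. This
is at most $\frac12$ outside a larger finite ball $B_1$.

We claim that the restriction of $p_\kappa$ to $B_1$ has spectral radius less than $1$.
This is clear for $\kappa>0$. If it failed for $\kappa=0$, then $B_1$ would contain a non
empty set which the chain never leaves. For $k$ in this set, $\sum_lp^n_0(k,l)|l|^2$ would
be bounded in $n$. By Lemma \ref{lem:diag}, this sum is
$\E\|\nabla(S_n\cdots S_1e_k)\|_{L^2}^2$. Along a trajectory of the flow, the derivatives
of the successive time one maps are i.i.d., by homogeneity. So the sum equals
$\E|\Pi_nk|^2$, which tends to infinity because $\lambda>0$. This proves the claim.

By continuity in $\kappa\in[0,1]$, the expected time before the chain leaves $B_1$ or is
killed is bounded by a constant $T_1$. Hence the expected number of visits to $B_0$ is at
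most $2T_1$, from any starting point. By \eqref{eq:drift},
$|\cdot|^{-\gamma}\leq4(L-P_\kappa L)+C\mathbf 1_{B_0}$ on $\Z^d_*$. We conclude by
applying $P_\kappa^n$ and summing over $n$.
\end{proof}

\section{Asymptotics of the spectrum and the proof of Theorem \ref{th:weak}}

\begin{proof}[Proof of Theorem \ref{th:weak}]
The bound on $\sum_k|k|^{-\gamma}m_\kappa(k)$ follows from Lemma \ref{lem:diag} and
Proposition \ref{pro:green}. In particular, $m_\kappa(k)$ is bounded in $\kappa$ for each
$k$.

Let $\psi$ be as in Proposition \ref{pro:pot}, and put $F(\xi)=\Phi_{\kappa N^2}(\xi/N)$.
Then $F-\oP_\kappa F=\psi(\cdot/N)$. By part 1 of that proposition,
$\sum_km_\kappa(k)F(k)$ is finite. So the relation $m_\kappa=m_\kappa P_\kappa+f_\kappa$
gives
\begin{equation}\label{eq:key}
 \sum_k\psi(k/N)m_\kappa(k)=\sum_kf_\kappa(k)F(k)-\sum_km_\kappa(k)\mathcal E(k),
\end{equation}
where
\[
 \mathcal E=\oP_\kappa F-P_\kappa F=F-P_\kappa F-\psi(\cdot/N).
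\]
By Proposition \ref{pro:pot}, the quantities $\sup F$ and
$\|F(|k|\,\cdot)\|_{C^{\gamma/2}(\mathcal A')}$ are bounded uniformly in $k,N,\kappa$. By
Proposition \ref{pro:inter}, there is therefore $\varepsilon>0$ with
\begin{equation}\label{eq:err}
 |\mathcal E(k)|\leq C|k|^{-2\varepsilon}.
\end{equation}
Thus the right side of \eqref{eq:key} is bounded uniformly in $N$ and $\kappa$. This
completes the proof of part 1.

Suppose now that $N\to\infty$ and $\kappa N^2\to a$, so that $\kappa\to0$. By Proposition
\ref{pro:pot}, $F(k)\to\Lambda_a(\psi)$ for each $k$. Hence the first sum on the right of
\eqref{eq:key} tends to $\chi\Lambda_a(\psi)$. For fixed $k$, $p_\kappa(k,\cdot)$ converges
in $\ell^1$ to a probability. So $P_\kappa F(k)\to\Lambda_a(\psi)$, and therefore
$\mathcal E(k)\to0$. By \eqref{eq:err} and part 1,
\[
 \sum_{|k|>K}m_\kappa(k)|\mathcal E(k)|
 \leq CK^{-\varepsilon}\sum_km_\kappa(k)|k|^{-\varepsilon}\leq CK^{-\varepsilon}.
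\]
It follows that the last sum in \eqref{eq:key} tends to $0$. This proves part 2 for even
non negative $\psi\in C^1_c(V_*)$. Since $m_\kappa$ and $\Lambda_a$ are symmetric, the
general case follows by linearity and uniform approximation, using part 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shell}]
Part 1 holds because $\Lambda_0$ gives no mass to spheres. For part 2, fix
$\varepsilon>0$. By part 1 there is $J$ such that, if $\kappa\leq N^{-2}$, the sum over
$2^j\leq|k|<2^{j+1}$ is within $\varepsilon$ of $(\chi/\lambda)\log2$ whenever
$J\leq j\leq\log_2N-J$. The other shells below $N$ contribute at most $CJ$.

For part 3, Lemma \ref{lem:wkb} gives $P_\kappa1(k)\leq(e^{-c\kappa|k|^2}+C/|k|)^2$. If
$\kappa$ is small and $|k|\geq\kappa^{-1/2}$, this is at most $1-c'$ for some $c'>0$. On the
other hand,
\[
 \sum_km_\kappa(k)(1-P_\kappa1(k))\leq\sum_kf_\kappa(k)\leq\chi .
\]
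So the modes $|k|\geq\kappa^{-1/2}$ have bounded total mass, and we apply part 2 with
$N=\kappa^{-1/2}$.
\end{proof}

\section{Individual modes and the proof of Theorem \ref{th:main}}

We now assume $C_3$. For $\omega\in\Omega^n$, let $\varphi_\omega$ be the time $n$ map,
lifted to $\R^d$. Let $\mathcal Y$ be the compact set of pairs
$(r,e)\in[0,\infty)\times\Sp$ with $re\in[-\pi,\pi]^d$. We define
\[
 E(x,r,e;\omega)=\int_0^1D\varphi_\omega(x+sre)\,e\,ds .
\]
This function is analytic, and it equals $(\varphi_\omega(x+re)-\varphi_\omega(x))/r$ for
$r>0$. For a matrix $J$ with $d$ rows we write $s(J)=\min_{|\theta|=1}|J^T\theta|$.

\begin{lemma}\label{lem:sub}
There is $n$ such that the open set
\[
 \mathcal O=\big\{\omega\in\Omega^n:\ s(\partial_\omega E(x,r,e;\omega))>0
 \text{ for all }(x,r,e)\in\T^d\times\mathcal Y\big\}
\]
has full measure.
\end{lemma}

\begin{proof}
Let $\varphi^{\omega'}$ be the time one map of $U^{\omega'}$, and put
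$Y_{(\omega',\sigma)}(y)=\varphi^{\omega'}(\sigma+y)-\varphi^{\omega'}(\sigma)$. Fix $x$,
and let $x_j$ be its position at time $j$. We replace the parameters
$\omega_j=(\omega'_j,\sigma_j)$ by $\tilde\omega_j=(\omega'_j,\sigma_j+x_{j-1})$. This
change of variables is triangular and preserves the measure of $\Omega^n$. Its derivative
and the inverse of its derivative are bounded by a constant depending on $n$. In the new
variables,
\[
 \varphi_\omega(x+y)-\varphi_\omega(x)
 =Y_{\tilde\omega_n}\circ\dots\circ Y_{\tilde\omega_1}(y).
\]
So $E$ becomes a function $\tilde E_n(r,e;\tilde\omega)$ which does not depend on $x$.

By $C_3$ and Sard's theorem, for each $(r,e)\in\mathcal Y$ there is $n$ such that
$\partial_{\tilde\omega}\tilde E_n(r,e;\cdot)$ has rank $d$ at some point. This property is
open in $(r,e)$. It persists when $n$ increases, because the maps $Y$ are diffeomorphisms.
By compactness, a single integer $n_0$ works for all $(r,e)$.

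Let $J=\partial_{\tilde\omega}\tilde E_{n_0}$. The analytic function $\det(JJ^T)$ does not
vanish identically in $\tilde\omega$, for any $(r,e)$. Hence, at each point of
$\mathcal Y\times\Omega^{n_0}$, one of its directional derivatives in $\tilde\omega$, of
some order $j\geq0$, is non zero. Recall that if $|f^{(j)}|\geq c$ on an interval and
$j\geq1$, then the set $\{|f|\leq\varepsilon\}$ has length at most
$C_j(\varepsilon/c)^{1/j}$ (see \cite{CCW}). Also $\det(JJ^T)\leq Cs(J)^2$. A finite
covering and Fubini's theorem therefore give $\tau>0$ with
\begin{equation}\label{eq:ball}
 \sup_{(r,e)\in\mathcal Y}\mathbb P\big(s(J(r,e;\cdot))\leq\varepsilon\big)
 \leq C\varepsilon^\tau\qquad(\varepsilon>0).
\end{equation}

Choose an integer $M$ with $M\tau>2d$. Take $n=Mn_0$ and split $\tilde\omega$ into $M$
blocks of length $n_0$. Fix $(x,r,e)$ with $r>0$. Let $r_ie_i$, with
$(r_i,e_i)\in\mathcal Y$, be the separation at the start of block $i$, reduced modulo
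$2\pi$. The flow is bi-Lipschitz on the torus, so $r_i\geq c_nr$. The derivative of
$\tilde E_n$ with respect to block $i$ is $(r_i/r)J(r_i,e_i;\cdot)$, multiplied on the left
by the derivative of the later maps $Y$. The latter has bounded inverse. Hence
\[
 s(\partial_\omega E)\geq c_n\max_{i\leq M}s\big(J(r_i,e_i;\text{block }i)\big).
\]
The pair $(r_i,e_i)$ depends only on the earlier blocks. So \eqref{eq:ball} gives
\[
 \mathbb P\big(s(\partial_\omega E(x,r,e;\cdot))\leq\varepsilon\big)
 \leq C_n\varepsilon^{M\tau}.
\]
The function $s(\partial_\omega E)$ is Lipschitz in $(x,r,e)$. The set
$\T^d\times\mathcal Y$ has an $\varepsilon$-net made of $O(\varepsilon^{-2d})$ points with
$r>0$. If $\omega\notin\mathcal O$, then $s(\partial_\omega E)\leq C_n\varepsilon$ at some
point of the net. Thus $\mathbb P(\mathcal O^c)\leq C_n\varepsilon^{M\tau-2d}$, and we let
$\varepsilon\to0$.
\end{proof}

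We fix this integer $n$ and we write $S=S_n\cdots S_1$. The adjoint $S^*$ is the solution
operator on $[0,n]$ for the field $w(t,x)=-u(n-t,x)$, whose time $n$ map is
$\varphi_\omega^{-1}$. So Lemma \ref{lem:wkb} approximates $S^*e_k$ by
\[
 v(x)=e^{-\kappa q(x,\omega;k)}e^{ik\cdot\varphi_\omega(x)} .
\]
Here $q$ is a quadratic form in $k$ whose coefficients are smooth in $(x,\omega)$, and
$q\geq c|k|^2$. Hence all the derivatives of $e^{-\kappa q}$ in $(x,\omega)$ are bounded
uniformly in $k$ and $\kappa$. From now on $\mathcal A$ is the annulus given by Lemma
\ref{lem:wkb} for this field. The following lemma is the local limit theorem announced in
the introduction.

\begin{lemma}\label{lem:llt}
Let $\zeta\in C_c^\infty(\mathcal O)$ take values in $[0,1]$, and put
$r_\zeta(k,l)=|k|^d\,\E[\zeta|\widehat v(l)|^2]$.

1) We have $r_\zeta(k,l)\leq C_\zeta$ for all $k,l,\kappa$.

2) For $(\theta,a)\in\Sp\times[0,\infty)$ there is a continuous function
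$r_{\zeta,\theta,a}$ on $\R^d$ such that, if $|k|\to\infty$, $\bar k\to\theta$ and
$\kappa|k|^2\to a$, then
\[
 \sup_l|r_\zeta(k,l)-r_{\zeta,\theta,a}(l/|k|)|\to0 .
\]
\end{lemma}

\begin{proof}
Put $K(y)=\E\big[\zeta\int v(x+y)\overline{v(x)}\,dx\big]$. Then
\[
 r_\zeta(k,l)=(2\pi)^{-d}\int_{|k|[-\pi,\pi]^d}K(z/|k|)\,e^{-iz\cdot l/|k|}\,dz .
\]
For $y=re$, the phase of $v(x+y)\overline{v(x)}$ is $r|k|\,\bar k\cdot E(x,r,e;\omega)$.
On the support of $\zeta$, the gradient of $\bar k\cdot E$ in $\omega$ is bounded below,
and its higher derivatives are bounded above. These bounds are uniform in
$x,r,e,\bar k$. Integrating by parts $d+1$ times in $\omega$, we obtain
\[
 |K(z/|k|)|\leq C_\zeta(1+|z|)^{-d-1}\qquad(z\in|k|[-\pi,\pi]^d).
\]
This gives part 1. In the limit of part 2, for each $z$,
\[
 K(z/|k|)\to\E\Big[\zeta\int e^{-2aq(x,\omega;\theta)}
 e^{i\theta\cdot D\varphi_\omega(x)z}\,dx\Big].
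\]
By dominated convergence this holds in $L^1(dz)$. So the Fourier transforms converge
uniformly, and their limit is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $M\geq0$ be a function on $\Z^d_*$ with $[M]=\sup_l|l|^dM(l)<\infty$. The seminorm
defined by $\|g\|_M^2=\sum_{l\neq0}M(l)|\widehat g(l)|^2$ satisfies
$\|g\|_M^2\leq C[M]\,\|g\|^2_{H^{-d/2}}$. By Lemma \ref{lem:diag},
\begin{equation}\label{eq:dual}
 MP_\kappa^n(k)=\E\|S^*e_k\|_M^2 .
\end{equation}
Let $\eta\in C_c(V_*)$ take values in $[0,1]$ and be equal to $1$ on $\mathcal A$. Given
$\varepsilon>0$, Lemma \ref{lem:sub} allows us to choose $\zeta$ as in Lemma \ref{lem:llt}
with $\E(1-\zeta)\leq\varepsilon$. We modify the right side of \eqref{eq:dual} in three
steps, using Lemma \ref{lem:wkb} with $s=d/2$.
\begin{itemize}
\item Replacing $S^*e_k$ by $v$ changes it by at most $C[M]\,|k|^{-d-1}$.
\item Inserting the factor $\eta(l/|k|)$ in the sum over $l$ changes it by at most
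$C[M]\,|k|^{-d-1}$.
\item Inserting the factor $\zeta$ in the expectation changes it by at most
$C\varepsilon[M]\,|k|^{-d}$.
\end{itemize}
Therefore
\begin{equation}\label{eq:star}
 \Big|\,|k|^dMP^n_\kappa(k)-\sum_lM(l)\,\eta(l/|k|)\,r_\zeta(k,l)\Big|
 \leq C_0\Big(\varepsilon+\frac1{|k|}\Big)[M],
\end{equation}
where $C_0$ does not depend on $\varepsilon$ or $\zeta$.

\emph{Part 1.} For fixed $j$, the Sobolev bounds show that $m_\kappa^{(j)}$ decays faster
than any power of $|k|$, uniformly in $\kappa$. So we may take $M=m^{(j)}_\kappa$ in
\eqref{eq:star}, with $\varepsilon=1/(4C_0)$. We have
\[
 M\leq m_\kappa^{(j+n)}=MP^n_\kappa+m_\kappa^{(n)}.
\]
Since $M\leq m_\kappa$, the sum in \eqref{eq:star} is bounded uniformly in $j,k,\kappa$, by
Lemma \ref{lem:llt} and part 1 of Theorem \ref{th:weak}. Hence $|k|^dM(k)\leq C+[M]/2$ for
$|k|\geq4C_0$. For $|k|<4C_0$ we have $|k|^dM(k)\leq C$, again by Theorem \ref{th:weak}. It
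follows that $[m_\kappa^{(j)}]\leq2C$, and we let $j\to\infty$.

\emph{Part 2.} Consider a sequence of pairs $(k,\kappa)$ with $|k|\to\infty$ and
$(\bar k,\kappa|k|^2)\to(\theta,a)\in\Sp\times[0,\infty]$. We use the relation
$m_\kappa=m_\kappa P^n_\kappa+m_\kappa^{(n)}$, in which the last term is $o(|k|^{-d})$.

If $a=\infty$, then \eqref{eq:dual}, part 1 and Lemma \ref{lem:wkb} give
$|k|^dm_\kappa(k)\to0$.

If $a<\infty$, we apply \eqref{eq:star} to $M=m_\kappa$. By Lemma \ref{lem:llt}, and by
Theorem \ref{th:weak} with $N=|k|$, the sum in \eqref{eq:star} converges to
$\chi\Lambda_a(\eta\,r_{\zeta,\theta,a})$. So every limit point of $|k|^dm_\kappa(k)$ is
within $C\varepsilon$ of this number, which does not depend on the sequence. As
$\varepsilon$ is arbitrary, $|k|^dm_\kappa(k)$ converges, and its limit depends only on
$(\theta,a)$.

In both cases we denote the limit by $(\chi/\lambda)\rho(\theta,a)$. Every point of the
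compact space $\Sp\times[0,\infty]$ is reached by such a sequence, and the convergence
holds along all of them. By a diagonal argument, $\rho$ is continuous and the convergence
is uniform, as stated.

It remains to identify $\rho$. Take $\kappa=a/N^2$ and $\psi\in C_c(V_*)$. By what we have
just proved, $\sum_k\psi(k/N)m_\kappa(k)$ is asymptotically a Riemann sum. Comparison with
Theorem \ref{th:weak} gives
\[
 \int_0^\infty\!\!\int_{\Sp}\psi(r\theta)\rho(\theta,ar^2)\,d\theta\,\frac{dr}r
 =\int_0^\infty\E\big[e^{-2ar^2Z}\psi(r\Theta)\big]\frac{dr}r .
\]
We take for $\psi$ the product of a function of $\theta$ and a function of $r$ which
concentrates at $r=1$. This gives $\rho(\theta,a)\,d\theta=\E[e^{-2aZ};\Theta\in d\theta]$.

\emph{Part 3.} The measure $\lambda\Lambda_a$ is non zero and has the continuous density
$H_a(\xi)=|\xi|^{-d}\rho(\bar\xi,a|\xi|^2)$. Since $\Lambda_a\oP_a=\Lambda_a$ and
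$\det A=1$,
\[
 H_a(\xi)=\E\big[e^{-2aQ(A^{-1}\xi)}H_a(A^{-1}\xi)\big].
\]
So the zero set of $H_a$ is invariant under $\Gamma^{-1}$. If $\Gamma=SL(d,\R)$, which is
transitive on $V_*$, this set is empty.
\end{proof}

We finish with the example.

\begin{proof}[Proof of Corollary \ref{cor:pie}]
Condition $C_1$ and the analyticity in $C_3$ are clear, with $p=0$. Follow one particle
during one period. Let $\vartheta_i$ be the argument of the sine which it meets in the
$i$-th shear. The map $\sigma\mapsto(\vartheta_1,\dots,\vartheta_d)$ is a measure
preserving bijection of $\T^d$. If $E_{ij}$ denote the matrix units, then
\[
 D\varphi_1=(I+\alpha\cos\vartheta_d\,E_{d,1})\cdots(I+\alpha\cos\vartheta_1\,E_{1,2}).
\]
So each matrix $I+sE_{i,i+1}$ with $|s|\leq\alpha$ is a value of $D\varphi_1$. Products of
these matrices contain the $d$ corresponding one parameter groups, which generate
$SL(d,\R)$. Hence $\Gamma=SL(d,\R)$ and $C_2$ holds. For the same reason, the second set in
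$C_3$ is the whole of $V_*$.

The $i$-th shear changes only the coordinate $y_i$ of the separation $y$ of two particles.
It adds to it the amount
\[
 2\alpha\sin(y_{i+1}/2)\cos(\vartheta_i+y_{i+1}/2).
\]
This amount can always be made zero. If $y_{i+1}\neq0$ modulo $2\pi$, it can also take any
small value. Starting from $y\neq0$, we can thus make all the coordinates non zero, one
after the other. We can then vary each of them in a small interval. So the first set in
$C_3$ has non empty interior.

The other assertions follow from Theorem \ref{th:main}, since $\rho$ is bounded below by a
positive constant on $\Sp\times[0,1]$.
\end{proof}

\end{document}
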